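\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\PER}{\operatorname{PER}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\spr}{\operatorname{sp}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\calB}{\mathcal{B}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

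\title{A rank bound for sumsets and a bound for Lenstra's constant from ultrametric projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ and $B$ be two disjoint $n$-element subsets of a field of characteristic zero. We show that the differences $a-b$, with $a\in A$ and $b\in B$, generate a multiplicative group of rank at least $c\sqrt n-1$, where $c>0$ is absolute. The theory of unit equations gives a bound of order $\log n$. Our proof matches $A$ to $B$ by repeated projections in an ultrametric, once at each place of a number field, and compares perimeters through the product formula.

We deduce a power lower bound in the Erd\H{o}s--Tur\'an problem on the prime factors of the sums $a+b$ from two sets. We also show that the Lenstra constant of a number field of degree $m$ is $O(m^2)$, in place of the classical bound $2^m$. Hence Lenstra's criterion for Euclidean fields holds for only finitely many fields, which was known under the generalized Riemann hypothesis. Further consequences concern products of sumsets and cycles of rational maps.
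\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about two finite sets $A$ and $B$ in a field whose mutual differences lie in a multiplicative group of small rank $r$. Unit equations bound the size of such sets exponentially in $r$ (see \cite{BS96}). We show (Theorem~\ref{thm.main}) that in characteristic zero the smaller set has $O((r+1)^2)$ elements, with an absolute constant. It is enough that the cross-ratios of the two sets lie in the group. The same bound holds in global function fields unless all cross-ratios are constant (Theorem~\ref{thm.ff}), and there the exponent $2$ is best possible. We do not determine the best exponent in characteristic zero.

The oldest question of this kind is due to Erd\H{o}s and Tur\'an \cite{ET34}: how many primes must divide $\prod_{a\in A,\,b\in B}(a+b)$ when $A$ and $B$ are $n$-element sets of positive integers? Gy\H{o}ry, Stewart and Tijdeman \cite{GST86} proved the lower bound $c\log n$, and Gy\H{o}ry, S\'ark\"ozy and Stewart \cite{GSS96} did the same for $ab+1$. We know of no later improvement in the order of these two-set bounds. We raise both to $c\sqrt n$ (Corollary~\ref{cor.primes}).

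Another such question comes from Lenstra's work on Euclidean number fields \cite{Len77}. He proved that a field is norm-Euclidean if it contains sufficiently many integers whose pairwise differences are units. In degree $m$ there are at most $2^m$ such integers, and he used this to show, under the generalized Riemann hypothesis, that his criterion fails in large degree. Pertile and Starichkova \cite{PS25} made that conditional statement explicit. We replace $2^m$ by $O(m^2)$ and remove the hypothesis (Corollaries~\ref{cor.lenstra} and~\ref{cor.euclid}). Likewise, we replace the bound of Morton and Silverman \cite{MS94} on cycles of rational maps, which is exponential in the degree of the field, by a polynomial one (Corollary~\ref{cor.cycles}).

The method grows out of the work of Grinberg and Petrov \cite{GP21} on Bhargava's $P$-orderings \cite{Bha97}. To compare the perimeters of two sets in an ultrametric space, they project the points of one set, one at a time, onto the unused points of the other. We use a two-sided version of this procedure and compute exactly how much is lost in the comparison (Lemma~\ref{lem.gap}). A single matching at each place then controls a sum over all pairs, and this is the source of the saving.

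Adding up local inequalities for average distances is a familiar device in arithmetic geometry; see \cite{HS99} and \cite{Ben07}. Closer to our subject is the one-set problem, which concerns $\prod_{a\neq a'}(a+a')$. To our knowledge, a bound of order $\sqrt n$ for it was announced in 2026 (see \cite{Bloom}).\footnote{We cite this announcement from memory. As we recall it, the argument also weighs nested congruence classes against a negativity property of a logarithmic kernel. We claim no novelty for the one-set case or for that general principle, and no proof below depends on it.} Our theorem treats two unrelated sets in any field of characteristic zero. Its bound depends on the rank alone, and not on the degree of the field or the number of places involved.

\section{The setup}

\subsection{Defining the cross rank}

The \emph{rank} of an abelian group $G$ is $\dim_\QQ(G\otimes\QQ)$.

\begin{definition}
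Let $A$ and $B$ be disjoint finite nonempty subsets of a field $F$. Their \emph{cross-ratios} are the elements
\[
\frac{(a-b)(a'-b')}{(a-b')(a'-b)}\qquad\text{with } a,a'\in A \text{ and } b,b'\in B .
\]
The \emph{cross rank} $r(A,B)$ is the rank of the subgroup of $F^\times$ that they generate.
\end{definition}

The cross rank does not increase when we pass to subsets. If all the differences $a-b$ lie in a group of rank $r$, then $r(A,B)\leq r$.

\subsection{Examples}

\begin{example}\label{exa.int}
Let $A=\{1,2,\ldots,n\}$ and $B=-A$. Then $r(A,B)$ is at most the number of primes up to $2n$, which is $O(n/\log n)$.
\end{example}

\begin{example}\label{exa.plane}
Let $I$ and $J$ be disjoint subsets of $\FF_q$ of size $\lfloor q/2\rfloor$. In $\FF_q(T)$, set
\[
A=\{\alpha+\beta T\mid \alpha\in\FF_q,\ \beta\in I\},\qquad
B=\{\alpha+\beta T\mid \alpha\in\FF_q,\ \beta\in J\}.
\]
Each $a-b$ is a polynomial of degree $1$. Thus $r(A,B)\leq q$, while $|A|=|B|=q\lfloor q/2\rfloor$. Some cross-ratio has the form $c^2T^2/(c^2T^2-1)$ with $c\neq0$, and so is not constant.
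\end{example}

\subsection{Distances and projections}

For the rest of this section and throughout the next, $A$ and $B$ are disjoint $n$-element sets, and $E=A\cup B$.

A \emph{distance function} $d$ assigns a real number $d(x,y)=d(y,x)$, possibly negative, to any two distinct points of $E$. It is an \emph{ultrametric} if
\[
d(x,y)\leq\max\{d(x,z),d(y,z)\}\qquad\text{for all distinct } x,y,z\in E .
\]
In this case, for each real $t$, the relation ``$x=y$ or $d(x,y)\leq t$'' is an equivalence relation. We write $\calB_t$ for its set of classes, and call these classes \emph{balls}. Any two balls are nested or disjoint.

A \emph{pair} $(X,Y)$ will always consist of subsets $X\subseteq A$ and $Y\subseteq B$ of equal size. A \emph{matching} of $(X,Y)$ is a bijection $\pi:X\to Y$, and its \emph{length} is $d(\pi)=\sum_{x\in X}d(x,\pi(x))$. Let $\ell_d(X,Y)$ be the smallest length of a matching.

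Following \cite{GP21}, a \emph{projection} of a point onto a set not containing it is a nearest point of that set. We build a \emph{projection matching} of $(X,Y)$ as follows. Choose $x\in X$ and $y\in Y$ with $d(x,y)$ minimal, so that each is a projection of the other onto the opposite set. Match them, delete them, and repeat.

\begin{lemma}\label{lem.proj}
Let $d$ be an ultrametric, and let $C$ be a ball. Any projection matching of $(X,Y)$ has exactly $\min\{|X\cap C|,|Y\cap C|\}$ edges inside $C$.
\end{lemma}

\begin{proof}
There cannot be more. If there were fewer, then some $x\in X\cap C$ and some $y\in Y\cap C$ would both be matched to points outside $C$. Let $C\in\calB_t$. Both of these edges have length greater than $t$. When the first of them was chosen, $x$ and $y$ were still available, and $d(x,y)\leq t$. This contradicts the rule.
\end{proof}

\section{Perimeters and gaps}

\subsection{Defining the gap}

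For $X\subseteq E$, the \emph{perimeter} $\PER_d(X)$ is the sum of $d(x,x')$ over all $2$-element subsets $\{x,x'\}$ of $X$. For $X\subseteq A$ and $Y\subseteq B$, we put $d(X,Y)=\sum_{x\in X,\,y\in Y}d(x,y)$.

\begin{definition}
The \emph{gap} of a pair $(X,Y)$ is
\[
\gap_d(X,Y)=d(X,Y)-\PER_d(X)-\PER_d(Y)-\ell_d(X,Y).
\]
\end{definition}

We need three more numbers attached to $d$. For $\theta:A\times B\to\RR$, write $\langle d,\theta\rangle=\sum_{a,b}d(a,b)\theta(a,b)$. The \emph{spread}, the \emph{excess} and the \emph{cut norm} of $d$ are
\begin{align*}
\spr(d)&=\max_\pi d(\pi)-\min_\pi d(\pi),\\
\ex(d)&=\max_\pi d(\pi)-\frac1n\,d(A,B),\\
\cut(d)&=\max_{\xi,\eta}\ \langle d,\xi\otimes\eta\rangle .
\end{align*}
Here $\pi$ ranges over the matchings of $(A,B)$, while $\xi:A\to[-1,1]$ and $\eta:B\to[-1,1]$ range over the functions with sum zero. The average length of a matching of $(A,B)$ is $d(A,B)/n$, so all three numbers are nonnegative. None of them changes if we add $w(x)+w(y)$ to $d(x,y)$, for any $w:E\to\RR$.

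\subsection{Basic properties}

\begin{lemma}\label{lem.basic}
Let $d$ be any distance function.
\begin{enumerate}
\item[\textbf{(a)}] The lengths of two matchings of the same pair differ by at most $\spr(d)$.
\item[\textbf{(b)}] If $n$ is even, then $\cut(d)$ is attained at functions $\xi=1_X-1_{X'}$ and $\eta=1_Y-1_{Y'}$, where $A=X\sqcup X'$ and $B=Y\sqcup Y'$ are partitions into halves.
\item[\textbf{(c)}] For any such $\xi$ and $\eta$, the number $\langle d,\xi\otimes\eta\rangle$ differs by at most $\spr(d)$ from
\[
\gap_d(X,Y)+\gap_d(X',Y')-\gap_d(X,Y')-\gap_d(X',Y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{(a)} Extend both matchings to $(A,B)$ by the same matching of the remaining points.

\textbf{(b)} A bilinear function on a product of two polytopes is maximal at a pair of vertices. A vertex of $\{\xi\in[-1,1]^A\mid\sum\xi=0\}$ has at least $n-1$ coordinates equal to $\pm1$. Since $n-1$ is odd, the last coordinate is an odd integer, and hence is $\pm1$ too.

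\textbf{(c)} The perimeters cancel, so the difference is
\[
\bigl(\ell_d(X,Y)+\ell_d(X',Y')\bigr)-\bigl(\ell_d(X,Y')+\ell_d(X',Y)\bigr).
\]
Each bracket is the length of a matching of $(A,B)$.
\end{proof}

\subsection{Gaps in an ultrametric}

\begin{lemma}\label{lem.gap}
If $d$ is an ultrametric, then every pair $(X,Y)$ satisfies
\[
\gap_d(X,Y)=\int_\RR\ \sum_{C\in\calB_t}\binom{\bigl|\,|X\cap C|-|Y\cap C|\,\bigr|}{2}\,dt\ \geq\ 0 .
\]
\end{lemma}

\begin{proof}
Let $k=|X|$, and let $t_0$ be the largest value of $d$. For distinct $x,y\in E$, we have
\begin{equation}\label{eq.layer}
d(x,y)=t_0-\int_{-\infty}^{t_0}[\,x\text{ and }y\text{ lie in the same class of }\calB_t\,]\,dt ,
\end{equation}
where the bracket is $1$ if the statement in it is true and $0$ otherwise. Let $\pi$ be a matching of $(X,Y)$. For a ball $C$, put $x_C=|X\cap C|$ and $y_C=|Y\cap C|$, and let $\pi_C$ count the edges of $\pi$ inside $C$. Since $k^2-2\binom k2-k=0$, the terms $t_0$ cancel in the following sum, and we get
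\begin{multline*}
d(X,Y)-\PER_d(X)-\PER_d(Y)-d(\pi)\\
=\int_{-\infty}^{t_0}\sum_{C\in\calB_t}\left(\binom{x_C}2+\binom{y_C}2-x_Cy_C+\pi_C\right)dt .
\end{multline*}
Always $\pi_C\leq\min\{x_C,y_C\}$. By Lemma~\ref{lem.proj}, a projection matching gives equality for all $C$ at once. It is therefore a shortest matching, and for it the summand equals $\binom{|x_C-y_C|}2$. For $t\geq t_0$, the only ball is $E$, which contributes $0$.
\end{proof}

The next estimate gains a factor $n$, and the rest of the paper rests on it.

\begin{proposition}\label{prop.ultra}
If $d$ is an ultrametric, then
\[
n\ex(d)\leq36\cut(d)+148\gap_d(A,B).
\]
\end{proposition}

\begin{proof}
Give each ball $C$ with $2\leq|C|<2n$ the weight $\lambda_C$ equal to the measure of $\{t\mid C\in\calB_t\}$. By \eqref{eq.layer}, we have $d(x,y)=t_0-\sum_{C\ni x,y}\lambda_C$.

Now replace each of these balls that has more than $n$ points by its complement, keeping its weight (and adding the weights if two sets coincide). The replaced balls form a chain, and each ball with at most $n$ points is contained in or disjoint from each of them. So any two sets of the new family are again nested or disjoint, and all of them have at most $n$ points. From now on, $C$ ranges over the new family. Put $a_C=|A\cap C|$ and $b_C=|B\cap C|$.

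Complementing a set does not change $|a_C-b_C|$, and it changes $1_C(x)1_C(y)$ by a function of the form $w(x)+w(y)$. Hence Lemma~\ref{lem.gap} gives
\[
\gap_d(A,B)=\sum_C\lambda_C\binom{|a_C-b_C|}2 ,
\]
and $d$ has the same excess and cut norm as $-g$, where $g(x,y)=\sum_{C\ni x,y}\lambda_C$. Since $g\geq0$, we obtain
\begin{equation}\label{eq.exg}
n\ex(d)\leq g(A,B)=\sum_C\lambda_Ca_Cb_C .
\end{equation}

Call $C$ \emph{lopsided} if $a_C>2b_C$ or $b_C>2a_C$, and \emph{fair} otherwise. Let $\Sigma_1$ and $\Sigma_2$ be the contributions of the lopsided and the fair sets to \eqref{eq.exg}. If $a>2b$ are nonnegative integers, then $a-b\geq a/2$ and $a-b-1\geq b$, so that $ab\leq4\binom{a-b}2$. Thus
\begin{equation}\label{eq.lop}
\Sigma_1\leq4\gap_d(A,B).
\end{equation}

Let $M_1,M_2,\ldots$ be the inclusion-maximal fair sets. They are disjoint. Put $p_i=a_{M_i}/n$ and $q_i=b_{M_i}/n$. Fairness and $p_i+q_i\leq1$ yield $p_i,q_i\leq2/3$. Choose independent uniform random signs $\varepsilon_i$, and define
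\[
\xi=\sum_i\varepsilon_i(1_{M_i}-p_i)\ \text{ on } A,\qquad
\eta=\sum_i\varepsilon_i(1_{M_i}-q_i)\ \text{ on } B .
\]
Both functions have sum zero and take values in $[-2,2]$. For $a\in A\cap M_i$ and $b\in B\cap M_i$, we have
\[
\EE\bigl[\xi(a)\eta(b)\bigr]=(1-p_i)(1-q_i)+\sum_{j\neq i}p_jq_j\geq\frac19 .
\]
Every fair set lies in some $M_i$. On the lopsided sets we use only $\xi(a)\eta(b)\geq-4$. It follows that
\[
4\cut(d)\geq\EE\langle g,\xi\otimes\eta\rangle\geq\frac19\Sigma_2-4\Sigma_1 .
\]
Hence $\Sigma_1+\Sigma_2\leq36\cut(d)+37\Sigma_1$. Combine this with \eqref{eq.exg} and \eqref{eq.lop}.
\end{proof}

\subsection{Gaps in the complex plane}

The function $\log|x-y|$ on $\CC$ is not an ultrametric. However, up to an additive constant, it is exactly an average of ultrametrics.

\begin{lemma}\label{lem.random}
There is an absolute constant $c_0>0$ with the following property. Let $E\subseteq\CC$ and $d(x,y)=\log|x-y|$. Then there is a random ultrametric $\rho$ on $E$ such that:
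\begin{enumerate}
\item[\textbf{(a)}] For all distinct $x,y\in E$, we have $\rho(x,y)\geq d(x,y)$ and $\EE\rho(x,y)=d(x,y)+c_0$.
\item[\textbf{(b)}] Let $o\in\CC$ and $R>0$. With probability at least $1/2$, there is a set $C\subseteq E$ that contains all points of $E$ within distance $R$ of $o$, contains no point farther than $23R$ from $o$, and (if nonempty) is a class of the partition $\calB_t$ of $\rho$ for all $t$ in an interval of length $\log2$.
\end{enumerate}
\end{lemma}

The construction is given in Section~\ref{sect.app}.

\begin{proposition}\label{prop.arch}
There are absolute constants $n_0$ and $C_1\geq148$ such that the following hold whenever $E\subseteq\CC$ and $d(x,y)=\log|x-y|$.
\begin{enumerate}
\item[\textbf{(a)}] Every pair satisfies $\gap_d(X,Y)+c_0n\geq0$.
\item[\textbf{(b)}] If $n\geq n_0$, then
\[
n\ex(d)+n^2\leq C_1\bigl(\cut(d)+\gap_d(A,B)+c_0n\bigr).
\]
\end{enumerate}
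\end{proposition}

\begin{proof}
Let $\rho$ be as in Lemma~\ref{lem.random}.

\textbf{(a)} The expectation of $\rho(X,Y)-\PER_\rho(X)-\PER_\rho(Y)$ exceeds the corresponding expression for $d$ by exactly $c_0|X|$. Also $\ell_\rho(X,Y)\geq\ell_d(X,Y)$. Using Lemma~\ref{lem.gap}, we find
\begin{equation}\label{eq.avg}
0\leq\EE\gap_\rho(X,Y)\leq\gap_d(X,Y)+c_0n .
\end{equation}

\textbf{(b)} Put $\Delta=\rho(A,B)-d(A,B)$, so that $\EE\Delta=c_0n^2$. From $\rho\geq d$ we get $n\ex(d)\leq n\ex(\rho)+\Delta$ and $\cut(\rho)\leq\cut(d)+\Delta$. Apply Proposition~\ref{prop.ultra} to $\rho$ and take expectations:
\begin{equation}\label{eq.arch1}
n\ex(d)\leq36\cut(d)+148\,\EE\gap_\rho(A,B)+37c_0n^2 .
\end{equation}

Fix an integer $Q$ such that a closed disc of radius $161$ can be covered by $Q$ closed discs of radius $1/2$. Set $n_0=2Q+1$ and $k=\lfloor n/n_0\rfloor\geq n/(2n_0)$. We claim that
\begin{equation}\label{eq.arch2}
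\cut(d)+\EE\gap_\rho(A,B)\geq k^2/6 .
\end{equation}

[\textit{Proof of \eqref{eq.arch2}:} Let $R>0$ be the smallest radius of a closed disc that contains at least $2k$ points of $A$ or at least $2k$ points of $B$. By symmetry, assume that the disc $D(o,R)$ contains at least $2k$ points of $A$. The minimality of $R$ shows that $D(o,161R)$ contains at most $2kQ$ points of each of $A$ and $B$. So we can choose $k$-element sets $X'\subseteq A$ and $Y'\subseteq B$ outside $D(o,161R)$.

\textit{Case 1:} The disc $D(o,23R)$ contains at least $k$ points of $B$.

Choose $k$-element sets $X\subseteq A$ and $Y\subseteq B$ in this disc. Take coordinates in which it is the unit disc. For $x\in X$, $y\in Y$, $x'\in X'$ and $y'\in Y'$, we then have $|x'|,|y'|>7$, and so
\[
\frac{|x-y|\,|x'-y'|}{|x-y'|\,|x'-y|}\leq\frac{2(|x'|+|y'|)}{(|x'|-1)(|y'|-1)}\leq\frac79 .
\]
Take logarithms and average over $x,y,x',y'$. With $\xi=1_{X'}-1_X$ and $\eta=1_Y-1_{Y'}$, this gives $\cut(d)\geq\langle d,\xi\otimes\eta\rangle\geq k^2\log(9/7)\geq k^2/6$.

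\textit{Case 2:} The disc $D(o,23R)$ contains fewer than $k$ points of $B$.

Then the set $C$ of Lemma~\ref{lem.random} \textbf{(b)}, when it exists, satisfies $|A\cap C|-|B\cap C|\geq k+1$. Lemma~\ref{lem.gap} yields $\EE\gap_\rho(A,B)\geq\frac12\binom{k+1}2\log2\geq k^2/6$.]

By \eqref{eq.arch2}, we have $n^2\leq24n_0^2\bigl(\cut(d)+\EE\gap_\rho(A,B)\bigr)$. Together with \eqref{eq.arch1} and \eqref{eq.avg}, this proves \textbf{(b)}.
\end{proof}

\section{The main theorems}

There is an effectively computable absolute constant $C_0\geq1$ for which the following two theorems hold.

\begin{theorem}\label{thm.main}
Let $A$ and $B$ be disjoint finite nonempty subsets of a field of characteristic zero. Then
\[
\min\{|A|,|B|\}\leq C_0\,\bigl(r(A,B)+1\bigr)^2 .
\]
\end{theorem}

\begin{theorem}\label{thm.ff}
The same inequality holds in a global function field, provided that at least one cross-ratio of $A$ and $B$ is not a constant.
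\end{theorem}

Example~\ref{exa.plane} shows that Theorem~\ref{thm.ff} is sharp up to the value of $C_0$.

The rank enters the proofs only through the following form of Auerbach's lemma.

\begin{lemma}\label{lem.auerbach}
Let $\mathcal V$ be a finite set with positive weights $\mu_v$. Let $\Theta\subseteq\RR^{\mathcal V}$ be a finite nonempty set whose span has dimension at most $r$. Then
\[
\sum_v\mu_v\max_{z\in\Theta}|z_v|\leq r\,\max_{z\in\Theta}\sum_v\mu_v|z_v| .
\]
\end{lemma}

\begin{proof}
Among the bases of the span that are contained in $\Theta$, choose one, say $z^1,\ldots,z^j$, whose determinant has the largest absolute value. By Cramer's rule, each $z\in\Theta$ is a combination of $z^1,\ldots,z^j$ with coefficients in $[-1,1]$. Thus $\max_z|z_v|\leq|z^1_v|+\cdots+|z^j_v|$. Multiply by $\mu_v$ and sum over $v$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm.main} and~\ref{thm.ff}.]
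Put $r=r(A,B)$. After passing to subsets, which lowers $\min\{|A|,|B|\}$ by at most $1$, we may assume that $|A|=|B|=n$ is even. We may also assume $n\geq n_0$. In Theorem~\ref{thm.ff}, we keep four points with a non-constant cross-ratio. The cross rank is now at most $r$.

In characteristic zero, we reduce to a number field. The $\QQ$-algebra generated by $E=A\cup B$ and by the inverses of all nonzero differences of elements of $E$ is finitely generated. By the Nullstellensatz, it has a homomorphism to $\overline\QQ$. This map is injective on $E$. It sends the group generated by the cross-ratios onto the group generated by the new cross-ratios, so it does not increase the cross rank.

Thus, in both cases, $E$ lies in a global field $K$. Choose absolute values $|\cdot|_v$ and positive weights $\mu_v$, for the places $v$ of $K$, such that
\begin{equation}\label{eq.pf}
\sum_v\mu_v\log|x|_v=0\qquad\text{for all }x\in K^\times .
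\end{equation}
For a number field, we use the usual absolute value of $\CC$ at the archimedean places, and we scale the weights so that these places have total weight $1$. Let $\delta_v=1$ if $v$ is archimedean and $\delta_v=0$ otherwise. Then $\delta=\sum_v\mu_v\delta_v$ is $1$ for a number field and $0$ for a function field.

Let $d_v(x,y)=\log|x-y|_v$ on $E$. This is an ultrametric when $\delta_v=0$, and it vanishes identically for all but finitely many $v$. Hence all the sums below are finite. Define
\[
G_v(X,Y)=\gap_{d_v}(X,Y)+\delta_vc_0n ,
\]
which is nonnegative by Lemma~\ref{lem.gap} and Proposition~\ref{prop.arch} \textbf{(a)}. Set
\[
U=\sum_v\mu_v\ex(d_v),\qquad W=\sum_v\mu_v\spr(d_v),\qquad H=W+\delta c_0n .
\]

\begin{quote}
\textit{Claim 1:} Every pair satisfies $\sum_v\mu_vG_v(X,Y)\leq H$.
\end{quote}

[\textit{Proof:} Fix a matching $\pi$ of $(X,Y)$. By \eqref{eq.pf}, each of $d_v(X,Y)$, $\PER_{d_v}(X)$, $\PER_{d_v}(Y)$ and $d_v(\pi)$ has weighted sum zero over $v$. Therefore
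\[
\sum_v\mu_v\gap_{d_v}(X,Y)=\sum_v\mu_v\bigl(d_v(\pi)-\ell_{d_v}(X,Y)\bigr),
\]
and this is at most $W$ by Lemma~\ref{lem.basic} \textbf{(a)}.]

Call $\theta:A\times B\to\RR$ \emph{balanced} if all its row sums and column sums vanish. The balanced arrays are spanned by the arrays $(1_a-1_{a'})\otimes(1_b-1_{b'})$. For such an array, $\langle d_v,\theta\rangle$ is $\log|\gamma|_v$ for a cross-ratio $\gamma$ that does not depend on $v$. Hence the vectors $(\langle d_v,\theta\rangle)_v$, with $\theta$ balanced, lie in a real vector space of dimension at most $r$. So Lemma~\ref{lem.auerbach} applies to any finite nonempty family of them.

\begin{quote}
\textit{Claim 2:} We have $W\leq4rU$.
\end{quote}

[\textit{Proof:} For a matching $\pi$ of $(A,B)$, let $\theta_\pi(a,b)=[\pi(a)=b]-1/n$. This array is balanced, and $\langle d_v,\theta_\pi\rangle\leq\ex(d_v)$. By \eqref{eq.pf}, the positive and negative terms of $\sum_v\mu_v\langle d_v,\theta_\pi\rangle$ cancel. Thus $\sum_v\mu_v|\langle d_v,\theta_\pi\rangle|\leq2U$. Since $\spr(d_v)\leq2\max_\pi|\langle d_v,\theta_\pi\rangle|$, the claim follows from Lemma~\ref{lem.auerbach}.]

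\begin{quote}
\textit{Claim 3:} We have $\sum_v\mu_v\cut(d_v)\leq5rH$.
\end{quote}

[\textit{Proof:} Let $\xi$ and $\eta$ come from partitions into halves, as in Lemma~\ref{lem.basic} \textbf{(b)}. Then $\xi\otimes\eta$ is balanced. In Lemma~\ref{lem.basic} \textbf{(c)} we may replace the four gaps by the values of $G_v$, because the added constants cancel. These values are nonnegative, so
\[
|\langle d_v,\xi\otimes\eta\rangle|\leq G_v(X,Y)+G_v(X',Y')+G_v(X,Y')+G_v(X',Y)+\spr(d_v).
\]
By Claim 1, the weighted sum of this over $v$ is at most $4H+W\leq5H$. Now apply Lemma~\ref{lem.auerbach} to the family of all such $\xi\otimes\eta$, and use Lemma~\ref{lem.basic} \textbf{(b)}.]

Propositions~\ref{prop.ultra} and~\ref{prop.arch} \textbf{(b)} say that every place satisfies
\[
n\ex(d_v)+\delta_vn^2\leq C_1\bigl(\cut(d_v)+G_v(A,B)\bigr).
\]
Sum this with the weights $\mu_v$. Claims 1 and 3, followed by Claim 2, give
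\begin{equation}\label{eq.final}
n\,(U+\delta n)\leq C_1(5r+1)H\leq C_1(5r+1)(4rU+c_0\delta n).
\end{equation}

Finally, $U+\delta n>0$. This is clear for a number field. In a function field, a non-constant cross-ratio $\gamma$ has $|\gamma|_v\neq1$ for some $v$. Then two matchings of $(A,B)$ that differ by one transposition have different $d_v$-lengths, and so $\ex(d_v)>0$.

Dividing \eqref{eq.final} by $U+\delta n$, we obtain $n\leq C_1(5r+1)\max\{4r,c_0\}$. This proves both theorems.
\end{proof}

\section{Prime factors and product sets}

Let $\omega(N)$ be the number of distinct prime factors of $N$. In this section, $c$ denotes a positive absolute constant.

\begin{corollary}\label{cor.primes}
Let $A$ and $B$ be finite sets of positive integers with $|A|,|B|\geq n\geq2$. Then
\[
\omega\Bigl(\prod_{a\in A,\ b\in B}(a+b)\Bigr)\geq c\sqrt n
\qquad\text{and}\qquad
\omega\Bigl(\prod_{a\in A,\ b\in B}(ab+1)\Bigr)\geq c\sqrt n .
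\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm.main} to $A$ and $-B$, and to $A$ and $\{-1/b\mid b\in B\}$. In the second case the differences are $(ab+1)/b$, and the denominators cancel in every cross-ratio. In both cases the cross rank is therefore at most the number $s\geq1$ of primes in question. Hence $n\leq4C_0s^2$.
\end{proof}

Both sets have to be large here. For $|B|=2$, Erd\H{o}s, Stewart and Tijdeman \cite{EST88} found arbitrarily large sets $A$ whose sums with $B$ involve only $O((\log|A|)^2)$ primes.

Shkredov \cite{Shk16} proved that a difference set $P=A-A$ of reals satisfies $|PP|\geq|P|^{13/12-o(1)}$, where $PP=\{xy\mid x,y\in P\}$. We get a larger exponent, and for sums of two different sets.

\begin{corollary}
Let $A,B\subseteq\RR$ have $n\geq2$ elements each, and let $P=A+B$. Then $|PP|\geq c\sqrt n\,|P|\geq c\,|P|^{5/4}$.
\end{corollary}

\begin{proof}
Let $Z=\{\log|x|\mid x\in P,\ x\neq0\}$, so that $|Z|\geq|P|/4$. Let $r$ be the dimension of the affine span of $Z$ over $\QQ$. We can choose disjoint subsets of $A$ and $-B$ of size $\lfloor n/2\rfloor$, and their cross rank is at most $r$. Thus $\lfloor n/2\rfloor\leq C_0(r+1)^2$.

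Freiman's lemma \cite[Lemma 5.13]{TV06} says that a finite set $Z$ of affine dimension $r$ has $|Z+Z|\geq(r+1)|Z|-\binom{r+1}2$. This is at least $(r+1)|Z|/2$, since $|Z|\geq r+1$. It remains to note that $|PP|\geq|Z+Z|$ and $|P|\leq n^2$.
\end{proof}

\section{The Lenstra constant}

Let $K$ be a number field of degree $m$ and discriminant $\Delta_K$, with $r_1$ real and $r_2$ complex places. Its \emph{Lenstra constant} $M(K)$ is the largest size of a set of integers of $K$ in which any two distinct elements differ by a unit. Reduction modulo a prime above $2$ gives $M(K)\leq2^m$. The field of $p$-th roots of unity, for a prime $p$, has $M(K)=m+1$; see \cite{Len77}.

\begin{corollary}\label{cor.lenstra}
Every number field satisfies $M(K)\leq3C_0(r_1+r_2)^2\leq3C_0m^2$.
\end{corollary}

\begin{proof}
Split a largest set into two parts, each of size at least $\lfloor M(K)/2\rfloor\geq1$. Their cross-ratios are units, and the unit group has rank $r_1+r_2-1$. Apply Theorem~\ref{thm.main}.
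\end{proof}

Lenstra's criterion \cite[Section 1]{Len77} states that $K$ is norm-Euclidean if
\begin{equation}\label{eq.lenstra}
M(K)>\min\left\{\frac{m!}{m^m}\Bigl(\frac4\pi\Bigr)^{r_2},\ \ \sigma_m\,\Gamma\Bigl(1+\frac m2\Bigr)\Bigl(\frac4{\pi m}\Bigr)^{m/2}\right\}\cdot|\Delta_K|^{1/2}.
\end{equation}
Here $\sigma_m$ is Rogers' bound for the density of sphere packings in $\RR^m$. It satisfies $\sigma_m^{1/m}\to2^{-1/2}$.

\begin{corollary}\label{cor.euclid}
Up to isomorphism, only finitely many number fields satisfy \eqref{eq.lenstra}.
\end{corollary}

\begin{proof}
The first entry of the minimum is at least $e^{-m}$. The $m$-th root of the second tends to $(\pi e)^{-1/2}>1/3$. So the minimum is at least $3^{-m}$ for large $m$. Odlyzko's unconditional bound \cite{Odl90} gives $|\Delta_K|\geq22^m$ for large $m$. Since $\sqrt{22}/3>3/2$, inequality \eqref{eq.lenstra} then forces $M(K)>(3/2)^m$. By Corollary~\ref{cor.lenstra}, the degree $m$ is bounded. For each $m$, inequality \eqref{eq.lenstra} and Corollary~\ref{cor.lenstra} bound $|\Delta_K|$, and Hermite's theorem finishes the proof.
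\end{proof}

\section{Cycles of rational maps}

Let $S$ be a set of $s$ places of a number field $K$, including the archimedean ones. Let $\varphi\in K(z)$ have degree at least $2$ and good reduction outside $S$. If $S$ contains $t$ finite places, then the bound of \cite{MS94} for the length of a cycle of $\varphi$ in $\mathbb P^1(K)$ is $\bigl(12(t+2)\log(5(t+2))\bigr)^{4[K:\QQ]}$. For polynomials, Benedetto \cite{Ben07} has a bound of order $s\log s$, with a constant that depends on the degree of the polynomial.

\begin{corollary}\label{cor.cycles}
If $\varphi$ has a cycle of length $N$ in $\mathbb P^1(K)$, then $N\leq C_0\,3^{\omega(N)}s^2$. Consequently $N=O_\varepsilon(s^{2+\varepsilon})$ for every $\varepsilon>0$, uniformly in $K$, $\varphi$ and $\deg\varphi$.
\end{corollary}

\begin{proof}
Assume $N\geq2$, and write the cycle as $(x_i)_{i\in\ZZ/N\ZZ}$ with $\varphi(x_i)=x_{i+1}$. Fix a prime $\pp\notin S$. For $x,y\in\mathbb P^1(K)$, let $e_\pp(x,y)$ be the $\pp$-adic valuation of the determinant of $\pp$-primitive coordinate vectors of $x$ and $y$. We use two standard facts \cite[Section 5]{MS95}:
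\[
e_\pp(x,z)\geq\min\{e_\pp(x,y),e_\pp(y,z)\},\qquad e_\pp(\varphi(x),\varphi(y))\geq e_\pp(x,y).
\]
The second fact and periodicity show that $e_\pp(x_i,x_j)$ depends only on $j-i$. The first then shows that $\{j\mid e_\pp(x_0,x_j)\geq h\}$ is a subgroup of $\ZZ/N\ZZ$ for each $h$. Hence $e_\pp(x_i,x_j)=e_\pp(x_0,x_1)$ whenever $j-i$ is coprime to $N$.

Let $A$ consist of the $x_i$ such that $i$ is congruent to one of $1,\ldots,\lfloor p/2\rfloor$ modulo every prime $p\mid N$. Let $B$ consist of the $x_j$ such that $j$ is congruent to one of $\lfloor p/2\rfloor+1,\ldots,p$ modulo every prime $p\mid N$. Both sets have at least $3^{-\omega(N)}N$ elements, and $j-i$ is always coprime to $N$. So all cross-ratios of $A$ and $B$ are $S$-units, and these form a group of rank $s-1$.

A M\"obius transformation over $K$ moves the cycle away from $\infty$ and preserves cross-ratios. Theorem~\ref{thm.main} now gives the first bound. The second follows from $3^{\omega(N)}=O_\varepsilon(N^\varepsilon)$.
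\end{proof}

\section{Relation to greedy perimeters}

In \cite[Theorem 4.1]{GP21}, projections show that a greedily chosen set has maximum perimeter. The step that makes this work is that replacing a point by its projection does not increase its distance to any point that is still unused. For a projection matching $x_i\mapsto y_i$, numbered in the order of construction, the same step gives
\[
d(y_i,y_j)\leq d(x_i,y_j)\qquad\text{and}\qquad d(x_i,x_j)\leq d(y_i,x_j)\qquad\text{for } i<j .
\]
Adding these inequalities proves $\gap_d(X,Y)\geq0$, and Lemma~\ref{lem.gap} measures their total slack.

There is an algebraic reading as well. For $d=\log|x-y|_v$, Cauchy's formula shows that $\PER_d(X)+\PER_d(Y)-d(X,Y)$ is the logarithm of $|\det(1/(x_i-y_j))|_v$. So the gap records by how much this determinant falls below the largest term of its expansion.

By Example~\ref{exa.plane}, an argument that uses only ultrametric inequalities and the product formula cannot lower the exponent $2$. In characteristic zero, Example~\ref{exa.int} only shows that $\min\{|A|,|B|\}$ can be of order $r\log r$.

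\begin{question}
In characteristic zero, is $\min\{|A|,|B|\}=O_\varepsilon\bigl((r(A,B)+1)^{1+\varepsilon}\bigr)$ for every $\varepsilon>0$?
\end{question}

\section{\label{sect.app}Appendix: A random ultrametric in the plane}

We use randomly shifted dyadic grids, as in \cite{Aro98}. Randomizing the direction and the scale as well makes the average exact.

\begin{proof}[Proof of Lemma~\ref{lem.random}.]
Choose $\tau\in[0,1)$ and a direction uniformly and independently. Let $\mathcal G_0$ be a uniformly translated grid of half-open squares, called cells, with this direction and with side $2^\tau$. For $j\leq0$, obtain $\mathcal G_{j-1}$ by quartering the cells of $\mathcal G_j$. For $j\geq0$, choose $\mathcal G_{j+1}$ uniformly among the four grids whose quartering is $\mathcal G_j$. Given $\tau$ and the direction, each $\mathcal G_j$ is a uniformly translated grid of side $2^{j+\tau}$.

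For a grid of side $L$ with uniform direction and translation, the probability that $x$ and $y$ share a cell has the form $p(|x-y|/L)$. It satisfies $p(z)\geq1-2z$. So almost surely any two points of $E$ share a cell of some $\mathcal G_j$. Let $\rho(x,y)$ be the logarithm of the diameter of the smallest such cell. Since the grids are nested, $\rho$ is an ultrametric. Clearly $\rho\geq d$.

\textbf{(a)} Fix $z\in\RR$. We have $\rho(x,y)\leq d(x,y)+z$ exactly when $x$ and $y$ share a cell of the coarsest grid whose cells have diameter at most $e^z|x-y|$. That grid has side $2^{-1/2-\tau'}e^z|x-y|$, where $\tau'$ is uniform in $[0,1)$ and independent of the direction. The probability of this event is therefore
\[
\int_0^1p\bigl(2^{1/2+\tau'}e^{-z}\bigr)\,d\tau'\ \geq\ 1-6e^{-z}.
\]
The integral does not depend on $x$ and $y$. Hence $\rho(x,y)-d(x,y)$ has a fixed distribution with finite mean, and we take $c_0$ to be this mean.

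\textbf{(b)} Exactly one of the grids has side $L\in[8R,16R)$. The disc $D(o,R)$ lies in one of its cells with probability at least $(1-2R/L)^2\geq9/16$. This cell has diameter less than $16\sqrt2R<23R$. Let $C$ be its intersection with $E$. If $C$ is nonempty, then $C\in\calB_t$ for all $t$ with $\log(\sqrt2L)\leq t<\log(2\sqrt2L)$.
\end{proof}

\begin{thebibliography}{GSS96}

\bibitem[Aro98]{Aro98} S. Arora, \emph{Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems}, J. ACM 45 (1998), 753--782.

\bibitem[Ben07]{Ben07} R. L. Benedetto, \emph{Preperiodic points of polynomials over global fields}, J. Reine Angew. Math. 608 (2007), 123--153.

\bibitem[BS96]{BS96} F. Beukers and H. P. Schlickewei, \emph{The equation $x+y=1$ in finitely generated groups}, Acta Arith. 78 (1996), 189--199.

\bibitem[Bha97]{Bha97} M. Bhargava, \emph{$P$-orderings and polynomial functions on arbitrary subsets of Dedekind rings}, J. Reine Angew. Math. 490 (1997), 101--127.

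\bibitem[Blo]{Bloom} T. F. Bloom, \emph{Erd\H{o}s Problem \#126}, \url{https://www.erdosproblems.com/126}.

\bibitem[EST88]{EST88} P. Erd\H{o}s, C. L. Stewart and R. Tijdeman, \emph{Some diophantine equations with many solutions}, Compositio Math. 66 (1988), 37--56.

\bibitem[ET34]{ET34} P. Erd\H{o}s and P. Tur\'an, \emph{On a problem in the elementary theory of numbers}, Amer. Math. Monthly 41 (1934), 608--611.

\bibitem[GP21]{GP21} D. Grinberg and F. Petrov, \emph{A greedoid and a matroid inspired by Bhargava's $p$-orderings}, arXiv:1909.01965.

\bibitem[GSS96]{GSS96} K. Gy\H{o}ry, A. S\'ark\"ozy and C. L. Stewart, \emph{On the number of prime factors of integers of the form $ab+1$}, Acta Arith. 74 (1996), 365--385.

\bibitem[GST86]{GST86} K. Gy\H{o}ry, C. L. Stewart and R. Tijdeman, \emph{On prime factors of sums of integers I}, Compositio Math. 59 (1986), 81--88.

\bibitem[HS99]{HS99} M. Hindry and J. H. Silverman, \emph{Sur le nombre de points de torsion rationnels sur une courbe elliptique}, C. R. Acad. Sci. Paris S\'er. I 329 (1999), 97--100.

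\bibitem[Len77]{Len77} H. W. Lenstra, Jr., \emph{Euclidean number fields of large degree}, Invent. Math. 38 (1977), 237--254.

\bibitem[MS94]{MS94} P. Morton and J. H. Silverman, \emph{Rational periodic points of rational functions}, Internat. Math. Res. Notices (1994), 97--110.

\bibitem[MS95]{MS95} P. Morton and J. H. Silverman, \emph{Periodic points, multiplicities, and dynamical units}, J. Reine Angew. Math. 461 (1995), 81--122.

\bibitem[Odl90]{Odl90} A. M. Odlyzko, \emph{Bounds for discriminants and related estimates for class numbers, regulators and zeros of zeta functions: a survey of recent results}, S\'em. Th\'eor. Nombres Bordeaux 2 (1990), 119--141.

\bibitem[PS25]{PS25} J. Pertile and V. Starichkova, \emph{On Lenstra's criterion for norm-Euclideanity of number fields and properties of Dedekind zeta-functions}, preprint, 2025.

\bibitem[Shk16]{Shk16} I. D. Shkredov, \emph{Difference sets are not multiplicatively closed}, Discrete Analysis 2016:17.

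\bibitem[TV06]{TV06} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
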